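\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\vL}{\mathbf{L}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\LIM}{LIM}

\title{Anchoring Finds Fixed Points up to the Sharp Lipschitz Constant $\pi/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Anchoring is exactly optimal for nonexpansive fixed-point problems. We ask how far beyond nonexpansiveness it can go, and consider operators $T$ all of whose iterates $T^n$ are $L$-Lipschitz. In a Hilbert space, such an operator with a bounded orbit is known to have a fixed point if $L<\sqrt2$, and it may have none if $L=\pi/2$. This gap dates from the 1970s. We close it: the threshold is exactly $\pi/2$. The proof uses a new form of anchoring, in which a whole ensemble of points is pulled toward its own mean with evenly spread weights. It gives an error bound that is sharp up to a factor $\sqrt5$, and it extends to amenable semigroups acting on CAT(0) spaces. It also gives deterministic algorithms with dimension-free polynomial complexity for every $L<\pi/2$, with an exponent that tends to the optimal one as $L\to1$.
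\end{abstract}

\section{Introduction}

For nonexpansive operators, anchoring is now well understood. Halpern's iteration attains the smallest possible worst-case fixed-point residual, it shares this guarantee with infinitely many other algorithms \citep{YKSR}, and the optimal fixed step-size algorithms have been classified \citep{YRG}. Much less is known about the scope of the mechanism. A bound on the Lipschitz constant of a single step cannot extend it: for every $L>1$, some $L$-Lipschitz self-map of the Hilbert ball has residual bounded away from zero \citep{LS}. The classical remedy is to let the operator expand but forbid the expansion from compounding, by requiring all its iterates to be $L$-Lipschitz. For this class even the existence of a fixed point is a long-standing problem. It holds when $L<\sqrt2$ and can fail when $L=\pi/2$, and to our knowledge the interval in between has been open since the work of \citet{Lifshitz} and \citet{Baillon}.

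In this work, we prove that a fixed point exists for every $L<\pi/2$, so the known counterexample is optimal. The fixed point is the limit of an anchoring scheme that uses $M+1$ equally spaced anchoring weights at once. The scheme converges when
\[
L<2M\sin\frac{\pi}{4M}.
\]
The case $M=1$ recovers the constant $\sqrt2$, and $M\to\infty$ gives $\pi/2$.

Thus the classical theorem is the first member of a family of anchoring mechanisms, and this family reaches every $L$ for which a fixed point is guaranteed. The same mechanism yields finite algorithms whose complexity does not depend on the dimension.

\subsection{Preliminaries}

Throughout, $\cH$ is a real Hilbert space, $C\subseteq\cH$ is nonempty, closed and convex, $\N=\{0,1,2,\dots\}$, and $L\ge1$. An operator $T\colon C\to C$ is \emph{uniformly $L$-Lipschitz} if
\[
\norm{T^nx-T^ny}\le L\norm{x-y}\qquad\text{for all }x,y\in C,\ n\in\N .
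\]
Equivalently, $T$ is nonexpansive for some metric $d$ with $\norm{x-y}\le d(x,y)\le L\norm{x-y}$; one can take $d(x,y)=\sup_n\norm{T^nx-T^ny}$. This metric need not come from a norm, and our algorithms have no access to it.

We write $\Fix T$ for the set of fixed points, and
\[
\Delta_n(x)=\max_{0\le s\le n}\norm{T^sx-x},\qquad \Delta(x)=\sup_n\Delta_n(x).
\]
If one orbit of a uniformly Lipschitz $T$ is bounded, then $\bigcup_nT^n(B)$ is bounded for every bounded $B\subseteq C$. This is the case when $C$ is bounded or $\Fix T\neq\emptyset$. The \emph{variance} of a finite list of points is their mean squared distance from their average.

\subsection{Related work}

\paragraph{Anchoring algorithms.}
The iteration of \citet{Halpern} converges in norm for nonexpansive operators \citep{Wittmann}. Its sharp residual rate is due to \citet{Lieder} and \citet{Kim}, and the matching lower bound to \citet{PR}. \citet{YKSR} found a second, horizon-dependent optimal mechanism and a continuum of optimal algorithms joining the two. The structure of this family is developed by \citet{YRG}, \citet{YG} and \citet{SW}. Anchoring was carried over to minimax problems by \citet{YR} and \citet{LK}.

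\paragraph{Expansive operators.}
\citet{Diakonikolas} and \citet{BCL} analyze Halpern-type iterations for operators with one-step Lipschitz constant above $1$. For general operators of this kind, the guarantees level off at a positive residual, as they must. We are not aware of earlier oracle complexity bounds for uniformly Lipschitz operators, even for $L<\sqrt2$.

\paragraph{Uniformly Lipschitz operators.}
\citet{GK73} introduced the class and obtained fixed points in Hilbert space for $L<\sqrt5/2$. \citet{Lifshitz} raised the constant to $\sqrt2$. Fixed-point-free examples with $L=\pi/2$ go back to \citet{Lifshitz} and \citet{Baillon}; see \citet[Chapter~16]{GK90}. The theorem was later extended to semigroups \citep{DR,IT,MT} and to CAT(0) spaces \citep{DKS}, and the fixed-point set was shown to be a H\"older retract \citep{Wisnicki}. All these extensions keep the constant $\sqrt2$.

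\paragraph{Sources of our tools.}
Invariant means and their barycenters appear in the semigroup literature just cited, where they are applied to single orbits. Lemma~\ref{lem:wirtinger} is a discrete Wirtinger inequality in the style of \citet{FTT}. Arc-length arguments producing the number $\pi$ were used for involutions by \citet{Koter}. The transfer of Wirtinger inequalities to CAT(0) spaces by majorization follows \citet{Gromov}. Our new step is to apply such an inequality along anchoring segments and average it over a stationary ensemble.

\subsection{Contribution and organization}

\paragraph{Contributions.}
We determine the exact constant in the fixed-point theorem for uniformly Lipschitz operators on Hilbert space. We also give a nearly sharp error bound and dimension-free algorithms throughout the range where the theorem holds.

\paragraph{Organization.}
Section~\ref{sec:summary} gives an overview. Section~\ref{sec:analysis} proves the main theorem, and Section~\ref{sec:sharp} shows that it is sharp. Section~\ref{sec:algorithms} presents the finite algorithms. Section~\ref{sec:cat} treats semigroups and CAT(0) spaces, and Section~\ref{sec:minimax} treats minimax problems in continuous time.

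\section{Summary of new results}
\label{sec:summary}

For each setup, we recall what was known and then state what is new. For an integer $M\ge1$, define
\[
\kappa_M=2M\sin\frac{\pi}{4M},\qquad
\lambda_M=\frac1M\cot\frac{\pi}{4M},\qquad
p_0=p_M=\frac1{2M},\quad p_1=\dots=p_{M-1}=\frac1M .
\]
The $p_i$ sum to $1$. We have $\kappa_1=\sqrt2$, $\kappa_2\approx1.531$, and $\kappa_M\uparrow\pi/2\approx1.571$.

\subsection{Existence of fixed points}

The classical argument replaces a point by the center of its orbit and repeats. Each repetition multiplies the radius of the orbit by at most $\sqrt{L^2-1}$, which is a contraction only when $L<\sqrt2$.

Our scheme, Ensemble Anchoring \eqref{alg:EA}, carries an ensemble $Y_j$ of points in place of one orbit. It starts from the orbit $Y_0=T^nx$ of a point $x\in C$ and iterates
\begin{equation}
\label{alg:EA}\tag{EA}
z_j=\E\,Y_j,\qquad
Y_{j+1}=T^n\Bigl(\bigl(1-\tfrac iM\bigr)z_j+\tfrac iM\,Y_j\Bigr).
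\end{equation}
In each step, the index $i\in\{0,\dots,M\}$ is averaged with weights $p_i$, and the time $n$ is averaged over all of $\N$. Each step multiplies the radius of the ensemble by at most $L/\kappa_M$. Consequently, if $L<\pi/2$ and $T$ has a bounded orbit, then $\Fix T\ne\emptyset$ and
\begin{equation}
\label{eq:errorbound}
\dist(x,\Fix T)\le\frac{\Delta(x)}{\sqrt{1-4L^2/\pi^2}}\qquad\text{for all }x\in C .
\end{equation}
The constant $\pi/2$ cannot be increased. For no $L\in[1,\pi/2)$ can the right side of \eqref{eq:errorbound} be reduced by more than a factor $\sqrt5$.

\subsection{Oracle complexity}

Let $R=\norm{x_0-x_\star}$, where $x_0$ is the initial point and $x_\star\in\Fix T$. For $L=1$, the iteration
\[
x_{k+1}=\frac{k+1}{k+2}Tx_k+\frac1{k+2}x_0
\]
gives $\norm{x_N-Tx_N}\le2R/(N+1)$. In high dimension, no deterministic algorithm with $N$ evaluations of $T$ does better \citep{Lieder,PR}.

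For every $L<\pi/2$, a finite version of \eqref{alg:EA} uses at most $N$ evaluations and returns $x$ with
\[
\norm{x-Tx}\le\frac{20R}{N^{\beta}},\qquad \beta=\frac{\delta}{4\log(5/\delta)},\qquad \delta=1-\frac{2L}{\pi}.
\]
A variant for $L$ close to $1$ has an exponent that tends to the optimal value $1$ as $L\to1$. We do not claim that these exponents are optimal for any fixed $L>1$.

\subsection{Minimax problems}

The descent--ascent flow of a convex-concave function is nonexpansive. We need only that the flow be uniformly $L$-Lipschitz with $L<\pi/2$, which allows nonconvex-nonconcave objectives. The gradient norm can then be reduced at the dimension-free rate $N^{-\beta}$ with $N$ evaluations of the flow.

\section{Analysis of Ensemble Anchoring}
\label{sec:analysis}

\setcounter{subsection}{-1}
\subsection{Preliminaries: Means}

A \emph{mean} on a set $\Omega$ is a linear functional $\E$ on the bounded real functions on $\Omega$ that satisfies $\inf\psi\le\E\psi\le\sup\psi$. We fix a Banach limit $\LIM$, that is, a mean on $\N$ with $\LIM_n\psi(n+1)=\LIM_n\psi(n)$.

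An \emph{ensemble} is a bounded map $Y\colon\Omega\to C$ together with a mean $\E$ on $\Omega$. Its barycenter $z=\E Y$ is the vector with $\ip zh=\E\ip Yh$ for all $h\in\cH$. It lies in $C$, since every closed half-space containing $C$ contains it. Expanding the square gives
\begin{equation}
\label{eq:variance}
\E\norm{Y-c}^2=\E\norm{Y-z}^2+\norm{z-c}^2\qquad\text{for all }c\in\cH .
\end{equation}

The ensemble is \emph{stationary} if $\E\,\phi(TY)=\E\,\phi(Y)$ for every $\phi\colon C\to\R$ that is bounded on bounded sets. By induction, the same then holds with $T^n$ in place of $T$. In particular, $\E\,T^nY=\E Y$ for all $n$.

\subsection{The anchoring inequality}

\begin{lemma}
\label{lem:wirtinger}
For any $f_0,\dots,f_M\in\cH$,
\[
\sum_{i=0}^Mp_i\norm{f_i}^2\le\frac{M}{\kappa_M^2}\sum_{i=0}^{M-1}\norm{f_{i+1}-f_i}^2+\lambda_M\ip{f_0}{f_M}.
\]
\end{lemma}

\begin{proof}
Let $\omega=\pi/(2M)$, $s_i=\sin i\omega$ and $c_i=\cos i\omega$. Define
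\begin{align*}
q_i&=c_1\bigl(\norm{f_i}^2+\norm{f_{i+1}}^2\bigr)-2\ip{f_i}{f_{i+1}}, && i=0,\dots,M-1,\\
V_i&=\frac{s_1}{s_i}\Bigl(c_i\bigl(\norm{f_0}^2+\norm{f_i}^2\bigr)-2\ip{f_0}{f_i}\Bigr), && i=1,\dots,M .
\end{align*}
We check in Appendix~\ref{app:identity} that, for $i=1,\dots,M-1$,
\begin{equation}
\label{eq:lyapunov}
V_i+q_i-V_{i+1}=\frac{\norm{s_{i+1}f_i-s_1f_0-s_if_{i+1}}^2}{s_is_{i+1}}\ge0 .
\end{equation}
Since $V_1=q_0$ and $V_M=-2s_1\ip{f_0}{f_M}$, summation gives $\sum_iq_i\ge-2s_1\ip{f_0}{f_M}$. On the other hand, $1-c_1=2\sin^2(\omega/2)$ gives
\[
\sum_{i=0}^{M-1}q_i=\sum_{i=0}^{M-1}\norm{f_{i+1}-f_i}^2-\frac{\kappa_M^2}{M}\sum_{i=0}^Mp_i\norm{f_i}^2 .
\]
Combine the two and use $2Ms_1/\kappa_M^2=\lambda_M$.
\end{proof}

\begin{lemma}[Anchoring inequality]
\label{lem:anchor}
Let $S\colon C\to\cH$ be $L$-Lipschitz. For $y,z\in C$ and $c\in\cH$,
\[
\sum_{i=0}^Mp_i\norm{S\bigl((1-\tfrac iM)z+\tfrac iMy\bigr)-c}^2
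\le\frac{L^2}{\kappa_M^2}\norm{y-z}^2+\lambda_M\ip{Sz-c}{Sy-c}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:wirtinger} to $f_i=S\bigl((1-\tfrac iM)z+\tfrac iMy\bigr)-c$, for which $\norm{f_{i+1}-f_i}\le L\norm{y-z}/M$.
\end{proof}

\subsection{Convergence of Ensemble Anchoring}

We first define \eqref{alg:EA} precisely. Let $\Omega_0=\N$, $\E_0=\LIM$ and $Y_0(n)=T^nx$. Given $(\Omega_j,\E_j,Y_j)$, put $z_j=\E_jY_j$ and $\Omega_{j+1}=\Omega_j\times\{0,\dots,M\}\times\N$, and define
\[
Y_{j+1}(\xi,i,n)=T^n\Bigl(\bigl(1-\tfrac iM\bigr)z_j+\tfrac iMY_j(\xi)\Bigr),\qquad
\E_{j+1}\psi=\LIM_n\sum_{i=0}^Mp_i\,\E_j\bigl[\psi(\cdot,i,n)\bigr].
\]
If $T$ is uniformly Lipschitz and has a bounded orbit, then every $Y_j$ is bounded. Every $Y_j$ is also stationary, because applying $T$ replaces the last index $n$ by $n+1$, and the outermost mean is shift invariant.

\begin{theorem}
\label{thm:main}
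Let $T\colon C\to C$ be uniformly $L$-Lipschitz with $L<\pi/2$, and suppose that $T$ has a bounded orbit. Choose $M$ with $\theta=L/\kappa_M<1$. Then, for every $x\in C$, the anchors $z_j$ of \eqref{alg:EA} converge in norm to a point $Px\in\Fix T$, and
\[
\norm{z_j-Px}\le\frac{\theta^{j+1}\Delta(x)}{\sqrt{1-\theta^2}},\qquad
\norm{x-Px}\le\frac{\Delta(x)}{\sqrt{1-\theta^2}} .
\]
In particular, \eqref{eq:errorbound} holds. The map $P$ is a retraction of $C$ onto $\Fix T$, and it is H\"older continuous on bounded sets with exponent $1-\log L/\log\kappa_M$.
\end{theorem}

\begin{proof}
Let $r_j^2=\E_j\norm{Y_j-z_j}^2$. Fix $n$. Apply Lemma~\ref{lem:anchor} with $S=T^n$, $y=Y_j(\xi)$ and $c=z=z_j$, and take the mean $\E_j$ over $\xi$. By stationarity, the last term becomes
\[
\lambda_M\ip{T^nz_j-z_j}{\E_jT^nY_j-z_j}=0 .
\]
Hence, for every $n$,
\[
\sum_{i=0}^Mp_i\,\E_j\norm{Y_{j+1}(\cdot,i,n)-z_j}^2\le\theta^2r_j^2 .
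\]
Take $\LIM_n$ and use \eqref{eq:variance}. This gives the first of the inequalities
\begin{equation}
\label{eq:contract}
\norm{z_{j+1}-z_j}^2+r_{j+1}^2\le\theta^2r_j^2,\qquad
\norm{z_0-x}^2+r_0^2\le\Delta(x)^2 .
\end{equation}
The second is \eqref{eq:variance} for $Y_0$ with $c=x$. In particular, $r_j\le\theta^j\Delta(x)$.

Put $F=\theta/\sqrt{1-\theta^2}$, so that $\theta\sqrt{1+F^2}=F$. By \eqref{eq:contract} and the Cauchy--Schwarz inequality,
\[
\norm{z_{j+1}-z_j}+Fr_{j+1}\le Fr_j,\qquad
\norm{z_0-x}+Fr_0\le\frac{\Delta(x)}{\sqrt{1-\theta^2}} .
\]
The first inequality telescopes. So $(z_j)$ converges to some $Px\in C$ with $\norm{z_j-Px}\le Fr_j$, and both stated bounds follow.

To see that $Px$ is fixed, use \eqref{eq:variance} with $c=Tz_j$ and then stationarity:
\[
\norm{Tz_j-z_j}^2+r_j^2=\E_j\norm{Y_j-Tz_j}^2=\E_j\norm{TY_j-Tz_j}^2\le L^2r_j^2 .
\]
Since $r_j\to0$ and $T$ is continuous, $T(Px)=Px$.

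Letting $M\to\infty$ gives \eqref{eq:errorbound}. If $x\in\Fix T$, then $\Delta(x)=0$ and $Px=x$. H\"older continuity is proved in Appendix~\ref{app:holder}.
\end{proof}

The order of the means is essential. For a single point $y$, the inner product in Lemma~\ref{lem:anchor} can have either sign. It cancels because we average over the old ensemble while $n$ is held fixed, and only afterwards average over $n$. The result is generally not the limiting distribution of one orbit, which is why we iterate on ensembles.

\section{Sharpness}
\label{sec:sharp}

The first part of the next proposition is the classical example \citep{Lifshitz,Baillon}. We include its proof because the second part is a deformation of it.

\begin{proposition}
\label{prop:sharp}
\textup{(i)} There is a uniformly $\frac\pi2$-Lipschitz self-map of the closed unit ball of $\ell^2$ with no fixed point.

\noindent\textup{(ii)} For every $L\in[1,\pi/2)$, there are a uniformly $L$-Lipschitz operator $T$ with exactly one fixed point, and a point $x\notin\Fix T$, such that
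\[
\dist(x,\Fix T)\ge\frac{1}{\sqrt5}\cdot\frac{\Delta(x)}{\sqrt{1-4L^2/\pi^2}} .
\]
\end{proposition}

\begin{proof}
Let $e_0,e_1,\dots$ be the standard basis of $\ell^2$, and let $U$ be the linear isometry with $Ue_n=e_{n+1}$. It fixes no unit vector. For a unit vector $\xi$ and an angle $\varphi\in[0,\pi/2]$, define the unit vector $g(\varphi,\xi)=\cos\varphi\,e_0+\sin\varphi\,U\xi$. Then
\begin{equation}
\label{eq:chord}
\norm{g(\varphi,\xi)-g(\varphi',\xi')}^2=4\sin^2\frac{\varphi-\varphi'}2+\sin\varphi\sin\varphi'\norm{\xi-\xi'}^2 .
\end{equation}

(i) Put $T(t\xi)=g(\pi t/2,\xi)$ for $t\in[0,1]$. For unit vectors $\xi,\xi'$ and $t,t'\ge0$, we have
\begin{equation}
\label{eq:polar}
\norm{t\xi-t'\xi'}^2=(t-t')^2+tt'\norm{\xi-\xi'}^2 .
\end{equation}
Comparing this with \eqref{eq:chord} shows that $T$ is $\frac\pi2$-Lipschitz. It maps into the unit sphere, where it agrees with $U$. Hence $T^n=U^{n-1}T$ for $n\ge1$, and $T$ has no fixed point.

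(ii) Choose $\alpha\in(0,\pi/2]$ with $L=\gamma\sin\alpha$, where $\gamma=\pi/(2\alpha)\ge1$. Let $C\subset\R\times\ell^2$ be the closed convex cone generated by the unit vectors $a=(\cos\psi,\ \sin\psi\,\xi)$ with $0\le\psi\le\alpha$. For $t\ge0$, define
\[
T(ta)=t\,\bigl(\cos\alpha,\ \sin\alpha\;g(\gamma\psi,\xi)\bigr).
\]
The quantity $\norm{a-a'}^2$ equals the right side of \eqref{eq:chord} with $\psi,\psi'$ in place of $\varphi,\varphi'$. By concavity of the sine, $|\sin\gamma u|\le\gamma|\sin u|$ whenever $|\gamma u|\le\pi/2$. Therefore $\norm{Ta-Ta'}\le L\norm{a-a'}$. Since $Ta$ and $Ta'$ are unit vectors and $L\ge1$, \eqref{eq:polar} shows that $T$ is $L$-Lipschitz on $C$.

The operator $T$ maps $C$ into its boundary, where it agrees with the isometry $I\oplus U$. So $T$ is uniformly $L$-Lipschitz and $\Fix T=\{0\}$. For $x=(1,0)$, we get $\dist(x,\Fix T)=1$ and $\Delta(x)=2\sin(\alpha/2)\le\alpha$. The claim follows from
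\[
1-\frac{4L^2}{\pi^2}=1-\frac{\sin^2\alpha}{\alpha^2}\ge\frac{\alpha^2}3-\frac{2\alpha^4}{45}\ge\frac{\alpha^2}5 . \qedhere
\]
\end{proof}

\section{Analysis of the finite algorithms}
\label{sec:algorithms}

The scheme \eqref{alg:EA} uses infinite time averages. In this section, we give deterministic algorithms that use only evaluations of $T$, convex combinations and inner products. By a \emph{segment of length $n$ from $y$} we mean the list $y,Ty,\dots,T^{n-1}y$.

\subsection{Polynomial complexity for every $L<\pi/2$}

A long segment is almost stationary over much shorter times. We can therefore imitate one step of \eqref{alg:EA} at the price of shortening the horizon. As with the dual algorithm of \citet{YKSR}, the total budget is fixed in advance.

Fix $M$ with $\theta=L/\kappa_M<1$, and fix integers $K\ge M+1$ and $J\ge0$. The algorithm \emph{Finite-EA} first computes the segment of length $2K^J$ from $x_0$. It then performs $J$ stages. A stage turns a segment $y_0,\dots,y_{n-1}$ into a segment of length $n'=n/K$, as follows.
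\begin{enumerate}
\item Compute the averages
\[
z=\frac1n\sum_{m=0}^{n-1}y_m,\qquad c_s=\frac1{n-n'+1}\sum_{m=0}^{n-n'}y_{m+s}\quad(0\le s<n'),
\]
and the segment of length $n'$ from $z$.
\item Choose $m_\star\in\{0,\dots,n-n'\}$ to minimize
\[
\sigma_m=\theta^2\norm{y_m-z}^2+\frac{\lambda_M}{n'}\sum_{s=0}^{n'-1}\ip{T^sz-c_s}{y_{m+s}-c_s}.
\]
\item Among the segments of length $n'$ from the points $w_i=(1-\tfrac iM)z+\tfrac iMy_{m_\star}$, $0\le i\le M$, keep one with the smallest variance.
\end{enumerate}
The last segment has length $2$, and its first point is the output.

\begin{theorem}
\label{thm:finite}
Let $T$ be uniformly $L$-Lipschitz with $L<\pi/2$, let $x_\star\in\Fix T$, and let $R=\norm{x_0-x_\star}$. Finite-EA uses at most $4K^J$ evaluations of $T$, and its output $x$ satisfies
\[
\norm{x-Tx}\le2L\rho^JR,\qquad\text{where }\rho=\frac{\theta\sqrt K+1}{\sqrt{K-1}} .
\]
For every $N\ge4$, the parameters can be chosen so that at most $N$ evaluations are used and
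\[
\norm{x-Tx}\le\frac{20R}{N^\beta},\qquad \beta=\frac{\delta}{4\log(5/\delta)},\qquad\delta=1-\frac{2L}\pi .
\]
\end{theorem}

\begin{proof}
Consider a stage whose input has variance $r^2$, and put $p=(n-n'+1)/n$. Then $1-1/K\le p<1$.

The vectors $y_{m+s}-c_s$ sum to zero over $0\le m\le n-n'$, so the inner products cancel in the average of the $\sigma_m$. Hence $\sigma_{m_\star}\le\theta^2r^2/p$. Apply Lemma~\ref{lem:anchor} with $S=T^s$, $y=y_{m_\star}$ and $c=c_s$, and average over $s$. This shows that some $i$ satisfies
\[
\frac1{n'}\sum_{s=0}^{n'-1}\norm{T^sw_i-c_s}^2\le\sigma_{m_\star}\le\frac{K}{K-1}\theta^2r^2 .
\]

Each $c_s$ is the average of a fraction $p$ of the input points. The remaining points have average $z-\frac p{1-p}(c_s-z)$. Convexity of the squared norm gives $r^2\ge\frac p{1-p}\norm{c_s-z}^2$, and so $\norm{c_s-z}\le r/\sqrt{K-1}$. By the triangle inequality, the segment from $w_i$ has root mean square distance at most $\rho r$ from $z$. The output of the stage therefore has variance at most $\rho^2r^2$.

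The initial segment lies within $LR$ of $x_\star$, so its variance is at most $L^2R^2$. The final variance is $\norm{x-Tx}^2/4$. This proves the first bound.

In each stage, the segment from $w_0$ is the one computed in step~1, and the segment from $w_M$ is part of the input. So a stage costs at most $Mn'$ evaluations, and the total is at most $2K^J\bigl(1+\frac M{K-1}\bigr)\le4K^J$. The choice of parameters is given in Appendix~\ref{app:parameters}.
\end{proof}

\subsection{Recovering the accelerated exponent as $L\to1$}

When $L$ is close to $1$, it suffices to restart from an average. The average must be taken at a time when the variance along the orbit has almost stopped decreasing.

Fix integers $K\ge4$ and $J\ge0$, and start from the pair $(x,n)=(x_0,K^J)$. Each of $J$ stages replaces $(x,n)$ by a pair $(x',n')$ with $n'=n/K$, as follows. Write $y_s=T^sx$, and let $c_\tau$ and $v_\tau$ be the average and the variance of $y_\tau,\dots,y_{\tau+n-1}$.
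\begin{enumerate}
\item Set $\tau=0$.
\item While some $s\in\{1,\dots,n'\}$ satisfies $v_{\tau+s}<v_\tau-v_0/K^2$, increase $\tau$ by the least such $s$.
\item Set $x'=c_\tau$.
\end{enumerate}

\begin{theorem}
\label{thm:near}
Let $T$ be uniformly $L$-Lipschitz with $L^2\le1+K^{-2}$, let $x_\star\in\Fix T$, and let $R=\norm{x_0-x_\star}$. For every $N\ge2K$, one can choose $J$ so that this algorithm uses at most $N$ evaluations and its output $x$ satisfies
\[
\norm{x-Tx}\le\frac{6K^2R}{N^{\,1-\log3/\log K}} .
\]
\end{theorem}

\begin{proof}
Consider one stage, and put $r=\Delta_n(x)$. Then $v_0\le r^2$. Variances are nonnegative, so the loop runs fewer than $K^2$ times. The stage therefore uses at most $K^2n'+n=(K+1)n$ evaluations.

Let $\tau$ be the final index, so that $v_\tau\le v_0$, and let $0\le s\le n'$. By \eqref{eq:variance},
\[
\norm{T^sc_\tau-c_{\tau+s}}^2+v_{\tau+s}=\frac1n\sum_{m=0}^{n-1}\norm{T^sc_\tau-T^sy_{\tau+m}}^2\le L^2v_\tau .
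\]
The stopping rule then gives
\[
\norm{T^sc_\tau-c_{\tau+s}}^2\le(L^2-1)v_\tau+\frac{v_0}{K^2}\le\frac{2r^2}{K^2}.
\]
Moreover, $\norm{c_{t+1}-c_t}=\norm{y_{t+n}-y_t}/n\le Lr/n$ for every $t$, so $\norm{c_{\tau+s}-c_\tau}\le Lr/K$. Hence
\[
\Delta_{n'}(x')\le\frac{(\sqrt2+L)r}K\le\frac{3r}K .
\]

Initially, $\Delta_n(x_0)\le(1+L)R\le3R$. After $J$ stages we have $n=1$, and so $\norm{x-Tx}\le3(3/K)^JR$. The total cost is at most $(K+1)\sum_{j=1}^JK^j\le2K^{J+1}$. Take the largest $J$ with $2K^{J+1}\le N$. Then $K^J>N/(2K^2)$, and the claim follows.
\end{proof}

Every nonexpansive operator is uniformly $L$-Lipschitz. The lower bound of \citet{PR} thus shows that the limiting exponent $1$ is the best possible.

\subsection{The exact range of norm convergence}

Small residuals do not imply convergence to a fixed point. The error bound of Theorem~\ref{thm:main} gives convergence as well.

\begin{proposition}
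\label{prop:strong}
For $L\ge1$, the following are equivalent.
\begin{itemize}
\item There is a deterministic algorithm whose iterates converge in norm to a fixed point for every uniformly $L$-Lipschitz operator with a bounded orbit.
\item $L<\pi/2$.
\end{itemize}
\end{proposition}

We defer the proof to Appendix~\ref{app:strong}. The algorithm there uses enumeration and is not meant to be efficient.

\section{Semigroups and CAT(0) spaces}
\label{sec:cat}

The proof of Theorem~\ref{thm:main} needs only an invariant way of averaging over time and a nonpositively curved space. A semigroup $\mathcal S$ is \emph{left amenable} if it carries a mean $\mathfrak m$ with $\mathfrak m_s[\psi(as)]=\mathfrak m_s[\psi(s)]$ for all $a\in\mathcal S$ and all bounded $\psi$. All commutative semigroups have this property, so commuting operators and flows are included.

\begin{theorem}
\label{thm:cat}
Let $(X,d)$ be a complete CAT(0) space, and let $\mathcal S$ be a left amenable semigroup. Let $T_s\colon X\to X$, $s\in\mathcal S$, be $L$-Lipschitz maps with $T_{as}=T_aT_s$. Suppose that $L<\pi/2$ and that some orbit is bounded. Then the set $Z$ of common fixed points is nonempty, and
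\[
\dist(x,Z)\le\frac{\sup_sd(T_sx,x)}{\sqrt{1-4L^2/\pi^2}}\qquad\text{for all }x\in X .
\]
Moreover, there is a retraction of $X$ onto $Z$ that is H\"older continuous on bounded sets.
\end{theorem}

The proof is in Appendix~\ref{app:cat}. Closed convex subsets of Hilbert spaces are CAT(0), so by Proposition~\ref{prop:sharp} the constant is again sharp.

\section{Continuous-time analysis for minimax problems}
\label{sec:minimax}

Let $\vL(u,v)$ be a function on a product of Hilbert spaces with $\ell$-Lipschitz gradient. We assume no convexity or concavity. Write $x=(u,v)$ and $A=(\nabla_u\vL,-\nabla_v\vL)$, and let $S_t$ be the flow of $\dot X=-A(X)$.

If $\vL$ is convex-concave, then every $S_t$ is nonexpansive. Uniformly Lipschitz flows form a larger class. For example, take $\vL(u,v)=\frac a2(u^2+v^2)+buv$ with $0<a<b$, which is strictly convex in $v$. Its flow is linear and conserves $b(u^2+v^2)+2auv$, so every $S_t$ is Lipschitz with constant $\sqrt{(b+a)/(b-a)}$. More generally, a flow is uniformly $L$-Lipschitz if some change of variables with bi-Lipschitz distortion $L$ makes it nonexpansive.

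\begin{corollary}
Suppose that every $S_t$, $t\ge0$, is $L$-Lipschitz with $L<\pi/2$, and that some trajectory is bounded. Then $\vL$ has a stationary point $x_\star$. For $N\ge4$, Finite-EA with at most $N$ evaluations of $T=S_{1/\ell}$ returns $x$ with
\[
\norm{\nabla\vL(x)}\le\frac{80\,\ell\norm{x_0-x_\star}}{N^\beta},
\]
where $\beta$ is as in Theorem~\ref{thm:finite}.
\end{corollary}

\begin{proof}
Gr\"onwall's inequality gives $\norm{A(S_tx)-Ax}\le(e^{\ell t}-1)\norm{Ax}$. Integrating over $[0,1/\ell]$, we get $\norm{Tx-x+Ax/\ell}\le(e-2)\norm{Ax}/\ell$. Hence
\[
\norm{\nabla\vL(x)}=\norm{Ax}\le\frac{\ell}{3-e}\norm{x-Tx}\le4\ell\norm{x-Tx}.
\]
Now apply Theorems~\ref{thm:main} and~\ref{thm:finite}.
\end{proof}

\section{Conclusion}

We have shown that $\pi/2$ is the exact threshold in the fixed-point theorem for uniformly Lipschitz operators on Hilbert space, and that anchoring reaches it. Two complexity questions remain. The first is the optimal exponent of the residual for a fixed $L>1$, where our bounds are probably far from tight. The second is the largest $L$ for which the residual can always be made small. This may exceed $\pi/2$, since the operator in Proposition~\ref{prop:sharp}(i) has approximate fixed points. It is finite, because the negative of a Lipschitz retraction of the Hilbert ball onto its sphere \citep{BS} is uniformly Lipschitz and has none.

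\appendix

\section{The Lyapunov identity \eqref{eq:lyapunov}}
\label{app:identity}

Both sides are quadratic forms in $f_0,f_i,f_{i+1}$, and $s_i,s_{i+1}>0$. On the left side, the addition formulas for the sine give the coefficients
\begin{align*}
\norm{f_0}^2&:\quad s_1\Bigl(\frac{c_i}{s_i}-\frac{c_{i+1}}{s_{i+1}}\Bigr)=\frac{s_1^2}{s_is_{i+1}},
&\ip{f_0}{f_i}&:\quad-\frac{2s_1}{s_i},\\
\norm{f_i}^2&:\quad\frac{s_1c_i}{s_i}+c_1=\frac{s_{i+1}}{s_i},
&\ip{f_0}{f_{i+1}}&:\quad\frac{2s_1}{s_{i+1}},\\
\norm{f_{i+1}}^2&:\quad c_1-\frac{s_1c_{i+1}}{s_{i+1}}=\frac{s_i}{s_{i+1}},
&\ip{f_i}{f_{i+1}}&:\quad-2 .
\end{align*}
Expanding the right side gives the same six coefficients.

\section{H\"older continuity in Theorem~\ref{thm:main}}
\label{app:holder}

Run \eqref{alg:EA} from $x$ and from $x'$, and mark the second run with primes. The sets $\Omega_j$ and the means $\E_j$ are the same in both runs. Since $\norm{z_j-z_j'}\le\sup\norm{Y_j-Y_j'}$, induction gives
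\[
\norm{z_j-z_j'}\le\sup\norm{Y_j-Y_j'}\le L^{j+1}\norm{x-x'} .
\]

Let $x\ne x'$ lie in a bounded set $B$. Choose $D>0$ that bounds both the diameter of $B$ and $\sup_B\Delta$. Put $t=\norm{x-x'}/D\le1$ and $\eta=1-\log L/\log\kappa_M\in(0,1]$. Choose $j\ge0$ with $\kappa_M^{-j-1}<t\le\kappa_M^{-j}$. Then $L^jt\le t^\eta$ and $\theta^j=\kappa_M^{-j\eta}\le\kappa_Mt^\eta$. With $F=\theta/\sqrt{1-\theta^2}$, we obtain
\[
\norm{Px-Px'}\le L^{j+1}tD+2F\theta^jD\le(L+2F\kappa_M)\,D\,t^\eta .
\]

\section{Omitted details from Section~\ref{sec:algorithms}}

\subsection{Parameters for Theorem~\ref{thm:finite}}
\label{app:parameters}

Take $M=\lceil\delta^{-1/2}\rceil$ and $K=1+\lceil16/\delta^2\rceil$, so that $M+1\le K\le25/\delta^2$. From $\sin u\ge u-u^3/6$, we get
\[
\kappa_M\ge\frac\pi2\Bigl(1-\frac{\pi^2}{96M^2}\Bigr)\ge\frac\pi2\Bigl(1-\frac\delta8\Bigr),
\qquad
\theta\le\frac{1-\delta}{1-\delta/8}\le1-\frac{7\delta}8 .
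\]
Also $\sqrt{K/(K-1)}\le1+\delta^2/32$ and $1/\sqrt{K-1}\le\delta/4$. Hence $\rho\le1-\delta/2$, and
\[
b:=\frac{\log(1/\rho)}{\log K}\ge\frac{\delta}{4\log(5/\delta)}=\beta .
\]
Since $\rho\ge\theta\ge2/\pi$, we also have $b<1$. Let $J$ be the largest integer with $4K^J\le N$. Then $\rho^{J+1}\le(4/N)^b\le4N^{-\beta}$. It follows that
\[
2L\rho^J\le2\pi^2N^{-\beta}\le20N^{-\beta}.
\]

\subsection{Proof of Proposition~\ref{prop:strong}}
\label{app:strong}

If $L\ge\pi/2$, no such algorithm exists, by Proposition~\ref{prop:sharp}(i). Suppose that $L<\pi/2$. Fix $\theta$ as in Theorem~\ref{thm:main}, and put $\Gamma=1+(1-\theta^2)^{-1/2}$.

Let $Q$ be the smallest set that contains $x_0$ and is closed under $T$ and under taking midpoints. List its points as $u_1,u_2,\dots$ by running through all finite expressions in these two operations. The closure $\overline Q$ is convex and $T$-invariant, so Theorem~\ref{thm:main} applies on $\overline Q$. Also, $\Delta(u)\le(1+L)\norm{u-x_\star}$ for every fixed point $x_\star$. Approximating the fixed point given by the theorem by points of $Q$, we obtain the following property:
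\begin{equation}
\label{eq:refine}
\text{if }q\in Q,\ r>0\text{ and }\Delta(q)\le r,\text{ then some }u\in Q\text{ has }\norm{u-q}\le\Gamma r\text{ and }\Delta(u)\le r/2 .
\end{equation}

We define the $n$th iterate $x_n$. Let $R_n=1+\lfloor\Delta_n(x_0)\rfloor$ and $q_0^n=x_0$. For $j=0,\dots,n-1$, let $q_{j+1}^n$ be the first $u$ among $u_1,\dots,u_n$ with
\[
\norm{u-q_j^n}\le\Gamma\,2^{-j}R_n\qquad\text{and}\qquad\Delta_n(u)\le2^{-j-1}R_n ,
\]
and stop if there is none. Let $x_n$ be the last point defined. This takes finitely many evaluations of $T$.

The integers $R_n$ are nondecreasing and bounded, so they eventually equal some $\bar R\ge\Delta(x_0)$. We claim that, for each $j$, the point $q_j^n$ is eventually defined and equal to a point $\bar q_j$ with $\Delta(\bar q_j)\le2^{-j}\bar R$. This holds for $j=0$. Suppose it holds for $j$, and let $u_a$ be the first point that satisfies the conclusion of \eqref{eq:refine} with $q=\bar q_j$ and $r=2^{-j}\bar R$. For large $n$, the point $u_a$ passes both tests. Each of the finitely many earlier points fails a test for large $n$, since $\Delta_n\uparrow\Delta$. So the claim holds for $j+1$ with $\bar q_{j+1}=u_a$.

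It follows that, for each $j$, we have $\norm{x_n-\bar q_j}\le2\Gamma\,2^{-j}\bar R$ for all large $n$. Thus $(x_n)$ is a Cauchy sequence, and its limit equals $\lim_j\bar q_j$. This limit is a fixed point, because $\norm{T\bar q_j-\bar q_j}\le2^{-j}\bar R$.

\section{Proof of Theorem~\ref{thm:cat}}
\label{app:cat}

Write $[z,y]_t$ for the point at fraction $t$ of the geodesic from $z$ to $y$. We use the following standard properties of complete CAT(0) spaces. For (a)--(c), see \citet{Sturm}.
\begin{itemize}
\item[(a)] $d([z,z']_t,y)^2\le(1-t)\,d(z,y)^2+t\,d(z',y)^2-t(1-t)\,d(z,z')^2$.
\item[(b)] $d([z,y]_t,[z',y']_t)\le(1-t)\,d(z,z')+t\,d(y,y')$.
\item[(c)] $d(y,z')^2+d(y',z)^2\le d(y,z)^2+d(y',z')^2+2\,d(y,y')\,d(z,z')$.
\item[(d)] For every finite cyclic sequence of points of $X$, there is a cyclic sequence in $\R^2$ with the same consecutive distances and with all other distances at least as large. This is the majorization theorem of \citet{Reshetnyak}, applied to a geodesic polygon.
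\end{itemize}

\paragraph{Barycenters.}
For an ensemble $Y$ in $X$, let $\Phi(c)=\E\,d(Y,c)^2$. This function is continuous, and by (a) it satisfies
\[
\Phi([z,c]_t)\le(1-t)\Phi(z)+t\,\Phi(c)-t(1-t)\,d(z,c)^2 .
\]
Taking $t=1/2$ shows that every minimizing sequence is a Cauchy sequence. So $\Phi$ has a unique minimizer $z$, which we call the barycenter. Letting $t\to0$ gives
\begin{equation}
\label{eq:catvar}
\Phi(c)\ge\Phi(z)+d(z,c)^2\qquad\text{for all }c\in X .
\end{equation}

Let $Y'$ be a second ensemble on the same set with the same mean, and let $z'$ be its barycenter. Adding \eqref{eq:catvar} for the two ensembles and using (c), we get $2\,d(z,z')^2\le2\,d(z,z')\,\E\,d(Y,Y')$. Hence
\begin{equation}
\label{eq:catlip}
d(z,z')\le\sup d(Y,Y').
\end{equation}

\paragraph{The anchoring inequality.}
Fix $M$ with $\theta=L/\kappa_M<1$. Let $S\colon X\to X$ be $L$-Lipschitz, and put $w_i=S([z,y]_{i/M})$. Apply (d) to the cycle $z,w_0,\dots,w_M$, and translate the resulting planar points so that they read $0,f_0,\dots,f_M$. Then $\norm{f_i}\ge d(w_i,z)$, with equality for $i=0$ and $i=M$. Also,
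\[
\norm{f_{i+1}-f_i}\le\frac{L\,d(y,z)}M,\qquad \norm{f_0-f_M}\ge d(w_0,w_M).
\]
Since $\lambda_M>0$, Lemma~\ref{lem:wirtinger} gives
\begin{equation}
\label{eq:catanchor}
\sum_{i=0}^Mp_i\,d(w_i,z)^2\le\theta^2d(y,z)^2+\frac{\lambda_M}2\Bigl(d(Sz,z)^2+d(Sy,z)^2-d(Sy,Sz)^2\Bigr).
\end{equation}

\paragraph{The iteration.}
Define \eqref{alg:EA} as in Section~\ref{sec:analysis}, with $(\mathcal S,\mathfrak m,T_s)$ in place of $(\N,\LIM,T^n)$ and with geodesics in place of line segments. All the ensembles are bounded. By left invariance of $\mathfrak m$, they are stationary under every $T_a$.

Let $\Phi_j(c)=\E_j\,d(Y_j,c)^2$ and $r_j^2=\Phi_j(z_j)$. Apply \eqref{eq:catanchor} with $S=T_s$, $z=z_j$ and $y=Y_j$, and take $\E_j$. By stationarity, the mean of the last parenthesis is
\[
d(T_sz_j,z_j)^2+\Phi_j(z_j)-\Phi_j(T_sz_j),
\]
which is at most $0$ by \eqref{eq:catvar}. Averaging over $s$ gives $\Phi_{j+1}(z_j)\le\theta^2r_j^2$.

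By \eqref{eq:catvar}, both inequalities in \eqref{eq:contract} now hold, with distances in place of norms and with $\Delta(x)=\sup_sd(T_sx,x)$. So $z_j$ converges to a point $Px$, with the bounds of Theorem~\ref{thm:main}. For every $s$, \eqref{eq:catvar} and stationarity give
\[
d(T_sz_j,z_j)^2\le\Phi_j(T_sz_j)=\E_j\,d(T_sY_j,T_sz_j)^2\le L^2r_j^2\to0 .
\]
Hence $Px$ is a common fixed point, and letting $M\to\infty$ gives the stated error bound. Finally, (b) and \eqref{eq:catlip} give $d(z_j,z_j')\le L^{j+1}d(x,x')$ for runs started at $x$ and $x'$. The argument of Appendix~\ref{app:holder} then shows that the retraction $P$ is H\"older continuous on bounded sets.

\end{document}
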